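\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\uu}{\mathbf u}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sv}{\mathfrak s}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title[Non-uniform hyperbolicity in forced maps]{Computable conditions for non-uniform hyperbolicity in quasi-periodically forced maps of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Jakobson type for smooth maps of any dimension driven by an irrational rotation. Its hypotheses concern finitely many iterates. It gives an explicit lower bound for the probability that a smooth forcing function, chosen at random once and for all, produces positive Lyapunov exponents almost everywhere and an SRB measure. No invariant volume, invariant cone field or strong dissipation is assumed. We obtain stochastic dynamics for the forced quadratic family at almost every parameter in whole intervals, for forced maps with folds and arbitrarily many expanding directions, and for the forced dissipative standard map with any Jacobian in $(0,1)$.
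\end{abstract}

\maketitle

\section{Introduction}

We study skew products
\[
F(\theta,x)=\bigl(\theta+\omega,\ f_{u(\theta)}(x)\bigr),\qquad \theta\in\T^r,\quad x\in M,
\]
where $f_u$ is a smooth family of maps of a $d$-dimensional manifold, possibly with critical points, and $u(\theta)$ is a smooth function. Write $Df^n$ for the derivative of $F^n$ along the fibre and $\sv_1\ge\dots\ge\sv_d$ for singular values. We call $F$ \emph{$(k,\gamma)$-expanding} on a compact forward invariant region if
\[
\liminf_{n\to\infty}\frac1n\log\sv_k\bigl(Df^n(\theta,x)\bigr)\ge\gamma>0
\]
for Lebesgue almost every point of the region. We call it \emph{$(k,\gamma)$-stochastic} if the region also carries an ergodic SRB measure with exactly $k$ positive Lyapunov exponents, all at least $\gamma$. Here SRB means that the conditional measures on unstable manifolds, taken in the inverse limit, are absolutely continuous. When $k=d$ such a measure is itself absolutely continuous.

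The model for results of this kind is the unforced family $x^2-a$. Let $\Omega^+$ be its set of parameters with an absolutely continuous invariant probability. This set has positive measure \cite{J,BC1}, although parameters with an attracting cycle are open and dense \cite{GS,Ly}. Luzzatto and Takahasi \cite{LT} derived an explicit lower bound for $|\Omega^+|$ from finitely checkable hypotheses. They proposed this as the beginning of a constructive theory of non-uniform hyperbolicity.

For dissipative systems of higher dimension even the qualitative theory is restricted. Parameter exclusion applies to strongly dissipative maps with one unstable direction \cite{BC2,MV,WY}. Other methods need a uniformly expanding direction that dominates the rest \cite{V,Ts}. The recent advances on the standard map \cite{BT,O,Sl} concern maps that preserve area. Much more can be proved if independent noise is added at every step \cite{LS,Sh,BXY1,BXY2}, but the system is then no longer deterministic.

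Quasi-periodic forcing is deterministic and has no entropy or hyperbolicity of its own. Chaos in forced quadratic maps has been seen numerically since \cite{Ka}. The rigorous work closest to our setting constructs attractors with a negative fibre exponent \cite{Bj}. We know of no earlier proof that a positive exponent occurs with positive probability in a natural class of forcing functions.

Our purpose is to give a criterion in the form proposed in \cite{LT} that applies to forced maps of every dimension. Roughly, if the maps $f_u$ with independent noise expand on average over one finite time, then most smooth quasi-periodic forcings of the same strength produce expansion for all time. Two limits should be stated plainly. The forcing cannot be removed, so we prove nothing about the unforced H\'enon map, for example. Also, the forcing is typical rather than prescribed: it may contain a given term such as $\cos2\pi\theta$, but it must also have a random part.

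Section~2 states the Main Theorem and Section~3 applies it. Sections~4--7 contain its proof.

\section{Statement of results}

Let $M$ be a closed Riemannian manifold of dimension $d$, let $D\subset M$ be compact with positive volume, and put $U=[-\frac12,\frac12]^p$. Let $(u,x)\mapsto f_u(x)$ be $C^\infty$, with $f_u(D)\subset D$ for $u\in U$. When $D$ is a cube or an annulus, we embed it in a torus and extend the maps smoothly. We consider
\[
F_a(\theta,x)=\bigl(\theta+\omega,\ f_{a+\alpha\phi(\theta)}(x)\bigr).
\]
The translation by $\omega$ is minimal, $\alpha>0$ is an amplitude, and $a$ ranges over a cube $\Omega\subset U$.

\subsection{The forcing}
The function $\phi:\T^r\to\R^p$ is a random Fourier series
\[
\phi(\theta)=\psi(\theta)+\sum_{h\in\mathbb Z^r}c_h\bigl(\xi_h\cos2\pi h\cdot\theta+\xi_h'\sin2\pi h\cdot\theta\bigr).
\]
Here $\psi$ is any fixed $C^\infty$ function and $\xi_h,\xi'_h$ are independent standard Gaussian vectors. The numbers $c_h\ge0$ decay faster than every power of $|h|=\max_l|h_l|$, so $\phi$ is almost surely $C^\infty$.

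Let $\phi_{\le T}$ be $\psi$ plus the terms with $|h|\le T$. Let $\|\phi\|_*$ be the supremum over $T$ of the sup norms and Lipschitz constants of $\phi_{\le T}$, taken with respect to maximum norms. It is almost surely finite. Each component of $\phi-\phi_{\le T}$ has covariance
\[
C_T(i)=\sum_{|h|>T}c_h^2\cos(2\pi i\,h\cdot\omega)
\]
between points $i$ steps apart on an orbit of the rotation. We assume throughout that $\phi$ is \emph{admissible}: there are $n_*$ and a non-decreasing function $T(n)$ such that, for $n\ge n_*$,
\begin{equation}\label{adm}
|C_{T(n)}(i)|\le n^{-2}C_{T(n)}(0)\quad(0<i<n),\qquad C_{T(n)}(0)\ge e^{-2n^{1/10}}.
\end{equation}

\begin{lemma}
The following series are admissible. We write $\|\cdot\|$ for the distance to $\mathbb Z$.

{\rm(a)} $r=1$, $\|n\omega\|\ge cn^{-\tau}$ for all $n\ge1$, and $c_h=\exp(-|h|^\beta)$ with $0<\beta<1/(20\tau+60)$. In particular $\beta=1/100$ works for almost every $\omega$.

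{\rm(b)} $r\ge42$, almost every $\omega$, and $c_h=e^{-|h|}$. In this case the random part of $\phi$ is real analytic.
\end{lemma}

\begin{proof}
(a) Take $T=\lceil n^{2\tau+6}\rceil$. Summation by parts gives $|C_T(i)|\le c_{T+1}^2/\|i\omega\|\le c^{-1}n^\tau c_{T+1}^2$. The first $\lfloor\sqrt T\rfloor$ terms give $C_T(0)\ge e^{-2}\lfloor\sqrt T\rfloor c_{T+1}^2$. Since $\sqrt T\ge n^{\tau+3}$ and $(T+1)^\beta\le n^{1/10}$ for large $n$, \eqref{adm} follows.

(b) By Borel--Cantelli, almost every $\omega$ satisfies $\prod_{l\ne l_0}\|i\omega_l\|\ge ci^{-2}$ for all $i\ge1$ and all $l_0$. The sum of $\cos(2\pi i\,h\cdot\omega)$ over a shell $|h|=R$ is a difference of two products of Dirichlet kernels. Telescoping bounds it by $Ci^2$, while the shell has at least $R^{r-1}$ points. Thus $|C_T(i)|\le Cn^2T^{1-r}C_T(0)$. Take $T=\lfloor n^{1/10}\rfloor-1$.
\end{proof}

\subsection{Computable starting conditions}
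Fix $1\le k\le d$. Let $\mathcal X$ be the bundle of pairs $z=(x,E)$, where $x\in D$ and $E\subset T_xM$ is a $k$-plane, and let $\nu$ be its normalized volume. Put $g_u(x,E)=(f_u(x),Df_u(x)E)$, with an arbitrary choice of plane where $Df_u(x)$ is singular. For $\uu=(u_0,\dots,u_{n-1})$ write $f_\uu$ and $g_\uu$ for the compositions. Let $\mm(A|E)$ be the minimum of $|Av|$ over unit vectors $v\in E$.

The conditions involve integers $\ell,N$, numbers $K\ge2$, $0<2t\le s\le1$, $\gamma>0$, and a compact set $V\subset U$. Put
\[
T_0=T(N^2),\qquad \sigma_0^2=(1+2N^{-2})\,\alpha^2C_{T_0}(0).
\]

\smallskip\noindent\textbf{(A1) Integrable critical set.} For $x\in D$ and $u\in U$,
\[
\|Df_u(x)\|\le K,\qquad \int_U\|Df_v(x)^{-1}\|^s\,dv\le K.
\]

\noindent\textbf{(A2) Non-degenerate forcing.} For $z\in\mathcal X$ and Borel $B\subset\mathcal X$,
\[
\Leb\{\uu\in U^\ell: g_\uu(z)\in B\}\le K\nu(B)^s.
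\]

\noindent\textbf{(A3) Expansion on average at one time.} Let $u_0,\dots,u_{N-1}$ be independent Gaussian vectors with covariance $\sigma_0^2I$ and arbitrary means in $V$. Then, for every $(x,E)\in\mathcal X$,
\[
\E\Bigl[\mathbf 1_{\{\uu\in U^N\}}\ \mm\bigl(Df_\uu(x)|E\bigr)^{-t}\Bigr]\le e^{-t\gamma N}.
\]

The essential condition is (A3). It bounds a finite-dimensional integral. By the Markov property it follows from the same inequality with $N$ replaced by any divisor of $N$ and $\sigma_0$ unchanged. The time that has to be checked can therefore be much shorter than $N$.

\subsection{Conditions on the constants}
We require
\begin{gather}
N\ge\ell,\qquad N^2\ge n_*,\qquad N^{1/4}\ge\max\Bigl\{\frac{100(p+r)}s,\ \log K,\ \log\frac1\alpha\Bigr\},\tag{C1}\\
\gamma\le\log K,\qquad \gamma':=\gamma-\frac2{tN^{1/4}}>0.\tag{C2}
\end{gather}
Let $\mathcal B$ be the event that $\alpha\|\phi\|_*\le K$ and that, for all $a\in\Omega$ and $\theta\in\T^r$,
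\[
a+\alpha\phi_{\le T_0}(\theta)\in V,\qquad a+\alpha\phi(\theta)\in U.
\]
This event only restricts the size of the forcing.

\subsection{The main result}

\begin{mainthm}
Assume {\rm(A1)--(A3)} and {\rm(C1)--(C2)}. There is an event $\mathcal G\subset\mathcal B$ with
\[
\PP(\mathcal G)\ge\PP(\mathcal B)-2e^{-N}
\]
such that, for each $a\in\Omega$, the following hold almost surely on $\mathcal G$.

{\rm(a)} $F_a$ is $(k,\gamma')$-expanding on $\T^r\times D$.

{\rm(b)} Suppose also that either $k=d$, or $Df_u(x)$ is invertible with $\|\wedge^{k+1}Df_u(x)\|\le1$ on $U\times D$. Then $F_a$ is $(k,\gamma')$-stochastic there.
\end{mainthm}

The event $\mathcal G$ does not depend on $a$. By Fubini's theorem, almost every $\phi\in\mathcal G$ gives these conclusions for almost every $a\in\Omega$ simultaneously. Thus we exclude forcing functions, and lose only a null set of parameters.

\subsubsection{The method}
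Along a finite orbit of the rotation, the high modes of $\phi$ are almost independent. We fix the modes one frequency band at a time and treat those not yet fixed as noise. The loss in passing from one band to the next depends on the logarithm of the remaining noise level. That noise stays independent for a much longer time, which makes the losses summable.

The use of the fine structure of a quasi-periodic function as a source of independence comes from the theory of Anderson localization; see Chan \cite{Cha} and Chulaevsky \cite{Chu}. Negative moments of derivatives are a standard tool for random matrix products \cite{LP}. Our checks of (A3) are related to the estimates for noisy maps in \cite{LS,Sh,BXY1,BXY2}, and use the binding argument of \cite{BC1}. Part (b) relies on theorems of Burguet \cite{Bu} and of Qian and Zhu \cite{QZ}.

\section{Estimates for the quadratic family and other examples}

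Fix an admissible $\phi$. We say that a property holds \emph{with high probability on} a parameter set if there are events of probability tending to $1$ on which it holds almost surely for each parameter in the set. We display only the fibre maps.

\begin{theorem}\label{T1}
For almost every $a_0\in\Omega^+$ there is $\gamma>0$ with the following property. As $\varepsilon\to0$, with high probability on $|a-a_0|\le\varepsilon$, the map
\[
x\mapsto x^2-a+\varepsilon\phi(\theta)
\]
is $(1,\gamma)$-stochastic on a region containing $\T^r\times[-a_0,a_0]$.
\end{theorem}

So, for most forcings, almost every parameter in a whole interval is stochastic, in contrast with the density of attracting cycles at $\varepsilon=0$. By dominated convergence, the expected measure of the parameters in $\Omega^+$ that cease to be stochastic tends to $0$.

\begin{theorem}\label{T2}
{\rm(a)} Let $a_0$ be as in Theorem~\ref{T1} and let $\mathcal C$ be a $d\times d$ matrix. There are $\gamma>0$ and $\eta_0(\varepsilon)>0$ such that, as $\varepsilon\to0$ with $|\eta|\le\eta_0(\varepsilon)$, the coupled map
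\[
x\mapsto(I+\eta\mathcal C)(x_1^2-a_1,\dots,x_d^2-a_d)+\varepsilon\phi(\theta)
\]
is $(d,\gamma)$-stochastic on a region containing $\T^r\times[-a_0,a_0]^d$, with high probability on $\max_l|a_l-a_0|\le\varepsilon$.

{\rm(b)} Let $\Phi:\T^d\to\R^d$ be $C^\infty$, with $\int|\det D\Phi|^{-s_0}<\infty$ for some $s_0\in(0,1]$. As $L\to\infty$, with high probability on $a\in\T^d$, the map
\[
x\mapsto L\Phi(x)+a+\phi(\theta)\pmod 1
\]
is $(d,(1-o(1))\log L)$-stochastic on $\T^r\times\T^d$.
\end{theorem}

Every real analytic $\Phi$ whose Jacobian is not identically zero satisfies the hypothesis of (b).

\begin{theorem}\label{T3}
Fix $b\in(0,1)$. As $L\to\infty$, with high probability on $|a|\le1$, the map
\[
(x,y)\mapsto(x+y',y'),\qquad y'=by+L\sin2\pi x+a+\phi(\theta),
\]
of $\T\times\R$ is $(1,(1-o(1))\log L)$-stochastic on its absorbing annulus.
\end{theorem}

In all cases we take, with $L=1/\varepsilon$ in Theorems \ref{T1} and \ref{T2}(a),
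\[
R=\lceil\log L\rceil,\quad N=\lceil R^{9/2}\rceil,\quad \alpha=1/R,\quad K=L^{C},\quad V=U,\quad \Omega=[-\tfrac14,\tfrac14]^p.
\]
The constant $C$ and the values of $s,t,\ell$ will not depend on $L$. Then (C1) holds for large $L$, $\PP(\mathcal B)\to1$ and $\gamma-\gamma'\to0$. Moreover, by \eqref{adm}, each $u_i$ in (A3) has density at most
\begin{equation}\label{dens}
\sigma_0^{-p}\le\bigl(Re^{N^{1/5}}\bigr)^p=L^{o(1)}.
\end{equation}
It remains to check (A1)--(A3). All expectations in this section are restricted to $\uu\in U^N$.

\subsection{Three preliminary lemmas}
Let $f(x)=x^2-a_0$ with $1<a_0<2$, let $\bar x$ be its positive fixed point, and put $z_n=f^n(0)$. For almost every $a_0\in\Omega^+$ there are $C,\lambda>0$ such that
\begin{equation}\label{CE}
D_n:=|Df^n(z_1)|\ge C^{-1}e^{\lambda n},\qquad |z_n|\ge C^{-1}n^{-2},\qquad |J|\le Ce^{-\lambda n}
\end{equation}
for all $n\ge1$ and all intervals $J\subset[-\bar x,\bar x]$ on which $f^n$ is monotone. The first two bounds are due to Avila and Moreira \cite{AM}. The third follows from the first by a theorem of Nowicki \cite{N}. Fix such an $a_0$, and choose symmetric compact intervals with
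\[
[-a_0,a_0]\subset\operatorname{int}D,\qquad D\subset\operatorname{int}D',\qquad D'\subset(-\bar x,\bar x),\qquad f(D')\subset\operatorname{int}D.
\]

\begin{lemma}\label{free}
Let $\delta$ be small, let $x\in D'$, and suppose $|f^i(x)|\ge\delta$ for $0\le i<n$. Then $|Df^n(x)|\ge c(\delta)e^{\lambda n}$ with $c(\delta)>0$. If also $|f^n(x)|\le4\delta$, then
\[
|Df^n(x)|\ge C^{-1}(\log\delta^{-1})^{-2}e^{\lambda n}.
\]
\end{lemma}

\begin{proof}
The point $x$ divides its maximal interval of monotonicity of $f^n$ in $[-\bar x,\bar x]$ into two parts. Let $J$ be either part. If its outer endpoint is $\pm\bar x$, then $|f^n(J)|$ is bounded below by a constant.

Otherwise some $f^{n-l}$, $1\le l\le n$, maps that endpoint to $0$. Then $f^l$ is monotone between $0$ and $f^{n-l}(x)$, an interval of length at least $\delta$. By \eqref{CE}, $l\le C\log\delta^{-1}$, and so $|f^n(J)|\ge c(\delta)$. Under the additional hypothesis, $|f^n(J)|\ge|z_l|-4\delta\ge C^{-1}(\log\delta^{-1})^{-2}$.

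By \eqref{CE} and the mean value theorem, the claimed bound holds at some point on each side of $x$. The minimum principle for maps with negative Schwarzian derivative gives it at $x$.
\end{proof}

A \emph{$\rho$-orbit} is a sequence in $D'$ with $y_{i+1}=f(y_i)+e_{i+1}$ and $|e_i|\le\rho$. Put
\[
\mathcal D(i,n)=\prod_{i\le l<n}|2y_l|,\qquad \kappa=\min\Bigl\{\frac{\lambda}{40\log4},\frac1{10}\Bigr\},\qquad \rho_*=\rho^{1-\kappa}.
\]

\begin{lemma}\label{pseudo}
There are $\gamma_0,C>0$ such that, for small $\rho$, every $\rho$-orbit satisfies
\[
\mathcal D(0,n)\ge\rho^{C}e^{\gamma_0n}\prod_{i<n}\min\{1,|y_i|/\rho_*\}.
\]
\end{lemma}

\begin{proof}
Fix a small $\delta$, and then take $\rho\le\delta^2$ small in terms of $\delta$.

\emph{Free stretches.} Choose $l_0$ with $c(\delta/2)e^{\lambda l_0}\ge2e^{\lambda l_0/2}$. Cut a stretch of length $l$ outside $(-\delta,\delta)$ into pieces of length $l_0$ and a last, shorter piece. Compare each piece with a true orbit and apply Lemma~\ref{free} with $\delta/2$. The stretch contributes at least $c'(\delta)e^{\lambda l/2}$ to $\mathcal D$. If it is followed by a point of $(-\delta,\delta)$, it contributes at least $C^{-1}(\log\delta^{-1})^{-2}e^{\lambda l/2}$.

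\emph{Binding periods.} Suppose $|y_i|<\delta$, and put $\Delta=\max\{y_i^2,\rho\}$. Let $P$ be the first $l\ge0$ with $\Delta D_l>c_0(l+1)^{-4}$, where $c_0$ is a small constant. Then $P\le C\log\Delta^{-1}$ by \eqref{CE}. The distances $d_l=|y_{i+1+l}-z_{1+l}|$ satisfy $d_0\le2\Delta$ and
\[
\frac{d_{l+1}}{D_{l+1}}\le\Bigl(1+\frac{d_l}{|z_{l+1}|}\Bigr)\frac{d_l}{D_l}+\frac{\Delta}{D_{l+1}}.
\]
Let $C_1=e^{1/4}(2+\sum_{l\ge1}D_l^{-1})$. By induction, $d_l\le C_1\Delta D_l$ for $l\le P$. Indeed, as long as this holds, \eqref{CE} gives
\[
\sum_{l<P}\frac{d_l}{|z_{l+1}|}\le CC_1c_0\sum_l(l+1)^{-2}\le\frac14.
\]
It follows that $\mathcal D(i,i+1+l)\ge|y_i|D_l$ for $l\le P$.

Now $|y_i|/\Delta\ge\Delta^{-\kappa}\min\{1,|y_i|/\rho_*\}$, both when $y_i^2\ge\rho$ and when $y_i^2<\rho$. For small $\delta$ we obtain
\[
\mathcal D(i,i+1+P)\ge\Delta^{-2\kappa/3}\min\{1,|y_i|/\rho_*\}.
\]
One factor $\Delta^{-\kappa/3}$ exceeds $e^{\gamma_0(P+1)}$ for a suitable constant $\gamma_0\le\lambda/2$. The other exceeds $C(\log\delta^{-1})^2$, and so cancels the constant from the preceding free stretch.

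Divide $[0,n)$ into alternating free stretches and binding periods. A last free stretch loses only a constant. A last, incomplete binding period has length at most $C\log\rho^{-1}$ and contributes at least $C^{-1}|y_i|$, so it loses at most a power of $\rho$.
\end{proof}

\begin{lemma}\label{amplify}
Let $\rho$ be small, put $m=\lfloor\frac1{10}\log_4\rho^{-1}\rfloor$, and let a $\rho$-orbit satisfy $|y_i|<\rho_*$. Then $|y_l|\ge\rho^{1/5}$ whenever $0<i-l\le m$. If $i\ge m$ and $e_{i-m}$ alone is varied over $[-\rho,\rho]$, then $y_i$ varies monotonically, with derivative of modulus at least $\rho^{-3\kappa}$.
\end{lemma}

\begin{proof}
We have $|f'|\le4$ and $4^m\le\rho^{-1/10}$. If $|y_l|<\rho^{1/5}$, then $|y_i-z_{i-l}|\le3\rho^{3/10}$. This contradicts the second bound in \eqref{CE}.

From time $i-m$ to time $i$, the varied orbits and the true orbit of $y_{i-m}$ all stay within $C\rho^{9/10}$ of the given one. Their derivatives therefore have the same sign and are within a factor $2$ of each other. Lemma~\ref{free} with $\delta=\rho^{1/5}/2$ bounds the derivative along the true orbit below by $C^{-1}(\log\rho^{-1})^{-2}\rho^{-4\kappa}$.
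\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}(a)}
Put $\rho=\varepsilon R$ and $f_u(x)=f(x+\rho u)$, and take $k=\ell=1$, $s=1/3$, $t=1/6$. The points $y_i=x_i+\rho u_i$ form a $\rho$-orbit with $e_i=\rho u_i$. This change of variables, with a translation of $\theta$, conjugates the maps $F_a$ to the maps in Theorem~\ref{T1} with parameter within $\rho/4$ of $a_0$. Condition (A1) is immediate. Condition (A2) follows from H\"older's inequality, because the density of $f_u(x)$ lies in $L^{3/2}$ with norm at most $L^C$.

For (A3), let $Y_i=(\rho_*/|y_i|)^{1/2}$ if $|y_i|<\rho_*$, and $Y_i=0$ otherwise. By \eqref{dens}, each $e_i$ has density at most $\rho^{-1-o(1)}$. For $i\ge m$, integrating over $e_{i-m}$ alone and using Lemma~\ref{amplify} bounds the expectation of $Y_i$ by
\[
\rho^{-1-o(1)}\cdot\rho^{3\kappa}\cdot4\rho_*\le\rho^{\kappa}.
\]
For $i<m$, integrating over $e_i$ gives the bound $\rho^{-1}$.

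Put $S_q=1+\sum_{qm\le i<(q+1)m}Y_i$, keeping only indices $i<N$. By Lemma~\ref{amplify}, at most one $Y_i$ in each sum is nonzero. Hence
\[
\prod_{i<N}\min\{1,|y_i|/\rho_*\}^{-t}\le\prod_qS_q^{1/2}.
\]
For $q\ge1$, the expectation of $S_q$ given the $e_i$ with $i<(q-1)m$ is at most $1+m\rho^\kappa\le2$. These $e_i$ determine $S_0,\dots,S_{q-2}$. Separate even and odd $q$ by Cauchy--Schwarz and apply Lemma~\ref{pseudo}:
\[
\E\,\mathcal D(0,N)^{-t}\le\rho^{-C}\,2^{N/m}\,e^{-t\gamma_0N}\le e^{-t\gamma_0N/2}.
\]
The last step holds because $m\to\infty$ and $N/\log\rho^{-1}\to\infty$. This proves (A3), and hence Theorem~\ref{T1}.

For Theorem~\ref{T2}(a), take $k=p=d$ and $f_u(x)=(I+\eta\mathcal C)\bigl(f(x_l+\rho u_l)\bigr)_{l\le d}$ on $D^d$. Conditions (A1) and (A2) hold as before. At $\eta=0$ the expectation in (A3) is at most $d\,e^{-t\gamma_0N/2}$. By (A1) its integrand is bounded in $L^2$, so the expectation is jointly continuous in $\eta$, the initial point and the means. By compactness, (A3) holds with rate $\gamma_0/3$ for small $\eta$. \qed

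\subsection{Proof of Theorem \ref{T2}(b)}
Take $f_u(x)=L\Phi(x+Ru)$, $k=p=d$, $\ell=1$, $s=s_0/(d+2)$ and $t=s/2$. The conjugacy is as above. If $u$ is uniform on $U$, then $x+Ru$ is uniform on $\T^d$. Since $\|Df_u(x)^{-1}\|\le C/(L|\det D\Phi(x+Ru)|)$, (A1) holds.

The set $\{|\det D\Phi|<\delta\}$ has measure at most $C\delta^{s_0}$. Its complement is covered by $C\delta^{-d}$ balls on which $\Phi$ is injective with Jacobian at least $\delta/2$. Therefore
\[
\Leb\{u:f_u(x)\in B\}\le C\delta^{s_0}+C\delta^{-d-1}\nu(B).
\]
Taking $\delta=\nu(B)^{1/(d+2)}$ gives (A2).

By \eqref{dens}, the conditional expectation of $\|Df_{u_i}(x_i)^{-1}\|^t$ given the past is at most $L^{-t+o(1)}$. Multiplying these bounds gives (A3) with $\gamma=(1-o(1))\log L$. \qed

\subsection{Proof of Theorem \ref{T3}}
Take $y'=by+L\sin2\pi x+Ru$ and $D=\{|y|\le(L+R)/(1-b)\}$, with $k=1$, $\ell=4$, $s=1/2$, $t=1/4$. The Jacobian is $b$, so (A1) and the hypothesis of part (b) hold. Write the tangent vector at time $i$ as $(v_i,v_i-v_{i-1})$. Then
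\[
v_{i+1}=\Gamma_iv_i-bv_{i-1},\qquad \Gamma_i=1+b+2\pi L\cos2\pi x_i.
\]

For (A2), let $\uu$ be uniform on $U^4$. Then $x_1,x_2,x_3$ are independent and uniform on $\T$, and $v_0,v_1$ are not random. Recall that $\Leb\{x:\cos2\pi x\in S\}\le C|S|^{1/2}$. If $|v_1|\ge L^{-2}|v_0|$, apply this to $v_2/v_1=\Gamma_1-bv_0/v_1$. Otherwise $|v_2|\ge|v_1|$, and we apply it to $v_3/v_2=\Gamma_2-bv_1/v_2$. Each step acts on directions with Lipschitz constants at most $L^C$, as does its inverse. In both cases we obtain
\[
\Leb\{(u_0,u_1):[v_2:v_3]\in S\}\le L^C|S|^{1/2}
\]
for every Borel set $S$ of directions. Given $u_0,u_1$, the point $(x_4,y_4)$ has density at most $1$. It determines $x_3=x_4-y_4$, and hence the map from $[v_2:v_3]$ to the final direction. Fubini's theorem and Cauchy--Schwarz give (A2).

For (A3) we use
\[
\int_0^1|A\cos2\pi x+B|^{-1/4}dx\le C(|A|+|B|)^{-1/4}.
\]
For $i\ge1$, the numbers $v_{i-1},v_i$ are determined before $u_{i-1}$ is drawn, and $x_i$ then has density at most $L^{o(1)}$. So the conditional expectation of $|v_{i+1}|^{-t}$ is at most $L^{o(1)}(L|v_i|)^{-t}$. For $i=1$ it is also at most $L^C$, since the initial vector has length one. This gives (A3) with $\gamma=(1-o(1))\log L$. \qed

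\section{Setting up the induction}

We now assume the hypotheses of the Main Theorem. For $j\ge0$ put
\[
n_j=N^{2^j},\quad T_j=T(n_{j+1}),\quad \bar\sigma_j^2=\alpha^2C_{T_j}(0),\quad \sigma_j^2=\Bigl(1+\frac2{n_{j+1}}\Bigr)\bar\sigma_j^2.
\]
By \eqref{adm} and (C1),
\begin{equation}\label{sigma}
\log\sigma_j^{-1}\le N^{1/4}+n_j^{1/5}\le2n_j^{1/4}.
\end{equation}
Let $\mathcal F_j$ be the $\sigma$-algebra generated by the $\xi_h,\xi_h'$ with $|h|\le T_j$.

\subsection{Weights}
A \emph{weight of length $m$} is a Borel function $w:\mathcal X\times U^m\to[0,\infty]$ such that
\begin{equation}\label{tame}
\int_{U^m}w(z,\uu)^2\,d\uu\le e^{m^{3/2}}\qquad\text{for all }z.
\end{equation}
We set $w=0$ for $\uu\notin U^m$. For a multiple $n$ of $m$, let $W_n(z,\uu)$ be the product of $w$ over the $n/m$ consecutive blocks of the orbit of $z$ driven by $\uu$. In particular $W_0=1$.

In the \emph{level $j$ chain} at $(a,\theta)$, the vectors $u_i$ are independent and Gaussian, with means $a+\alpha\phi_{\le T_j}(\theta+i\omega)$ and covariance $\sigma_j^2I$. Let $Z_j(a,\theta,z,n)$ be the expectation of $W_n(z,\uu)$ for this chain. It is an $\mathcal F_j$-measurable random variable. Let $Z_j^*(n)$ be its supremum over $\Omega\times\T^r\times\mathcal X$. By the Markov property,
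\begin{equation}\label{submult}
Z_j^*(n+n')\le Z_j^*(n)Z_j^*(n').
\end{equation}
Finally, let $\widehat W_n(a,\theta,z)$ be the value of $W_n$ for the true forcing $u_i=a+\alpha\phi(\theta+i\omega)$.

\subsection{Inductive assumptions}
Fix $j_0\ge0$ and a weight $w$ of length $m=n_{j_0}$. Define $\zeta_{j_0}=0$ and $\zeta_{j+1}=\zeta_j+n_{j+1}^{-1/8}$. Then $\zeta_j\le2m^{-1/4}$ for all $j$. The inductive assumption is
\begin{equation}
Z_j^*(n)\le\exp\bigl(\zeta_jn+n_j^{7/8}\bigr)\quad\text{for all multiples $n$ of $m$}.\tag*{$(H)_j$}
\end{equation}

\begin{proposition}\label{prop}
Let $\mathcal A$ be the event $Z_{j_0}^*(m)\le1$. There is an event $\mathcal G(w)\subset\mathcal A\cap\mathcal B$, with
\[
\PP\bigl((\mathcal A\cap\mathcal B)\setminus\mathcal G(w)\bigr)\le2e^{-m},
\]
on which $(H)_j$ holds for every $j\ge j_0$. For each $(a,\theta,z)$, almost surely on $\mathcal G(w)$,
\[
\limsup_{n\to\infty,\ m|n}\frac1n\log\widehat W_n(a,\theta,z)\le2m^{-1/4}.
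\]
\end{proposition}

The proof occupies Sections 5 and 6.1. It rests on the following comparison.

\begin{lemma}\label{compare}
For $n\le n_{j+1}$ and each $(a,\theta,z)$, both $\E[Z_{j+1}(a,\theta,z,n)\mid\mathcal F_j]$ and $\E[\widehat W_n(a,\theta,z)\mid\mathcal F_j]$ are at most $e^{3p}Z_j(a,\theta,z,n)$.
\end{lemma}

\begin{proof}
Put $Q=n_{j+1}$. Let $\Sigma_j$ be the covariance matrix of the vector
\[
\bigl(\alpha(\phi-\phi_{\le T_j})(\theta+i\omega)\bigr)_{i<n}.
\]
Summing rows in \eqref{adm} gives $\|\Sigma_j-\bar\sigma_j^2I\|\le\bar\sigma_j^2/Q$. In the same way,
\[
\|\Sigma_{j+1}-\sigma_{j+1}^2I\|\le3\bar\sigma_{j+1}^2/n_{j+2}\le\bar\sigma_j^2/Q.
\]
Both conditional expectations integrate $W_n$ against a Gaussian law whose mean is that of the level $j$ chain. The covariances are $\Sigma_j-\Sigma_{j+1}+\sigma_{j+1}^2I$ and $\Sigma_j$ respectively. Each lies between $(1-2/Q)\bar\sigma_j^2I$ and $\sigma_j^2I$. The density of either law is therefore at most
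\[
\Bigl(\frac{Q+2}{Q-2}\Bigr)^{pn/2}\le e^{3p}
\]
times that of the level $j$ chain.
\end{proof}

\section{Positive measure in parameter space}

Here we prove the inductive step. Put $Q=n_{j+1}$, so that $m\le Q^{1/2}$ and $Q^{1/8}\ge100(p+r)/s$. Throughout, $n$ denotes a multiple of $m$.

\subsection{The exclusion}

\begin{lemma}\label{exclusion}
Outside an event of probability at most $e^{-n_j}$, the conditions $(H)_j$ and $\mathcal B$ together imply
\begin{equation}\label{avg}
\int Z_{j+1}(a,\theta,z,n)\,d\nu(z)\le\exp\bigl(\zeta_jn+2Q^{3/4}\bigr)
\end{equation}
for all $a\in\Omega$, $\theta\in\T^r$ and $n\le Q$.
\end{lemma}

\begin{proof}
Put $\Delta=\exp(-5Q^{1/4})$. Choose a $\Delta$-net in $\Omega\times\T^r$ with at most $(2/\Delta)^{p+r}\le e^{Q^{1/2}}$ points. The event $(H)_j$ belongs to $\mathcal F_j$. On it, Lemma~\ref{compare} bounds the conditional expectation of the integral in \eqref{avg} by $e^{3p}\exp(\zeta_jn+Q^{1/2})$.

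Exclude those $\phi$ satisfying $(H)_j$ for which the integral exceeds $e^{Q^{3/4}}$ times this bound, at some net point and some $n\le Q$. By Markov's inequality, the excluded probability is at most
\[
Qe^{Q^{1/2}}e^{-Q^{3/4}}\le e^{-Q^{1/2}}=e^{-n_j}.
\]

On $\mathcal B$, moving $(a,\theta)$ to a nearest net point changes each coordinate of each mean by at most $2K\Delta$. These coordinates are bounded by $K+\frac12$. On $U^n$, the logarithm of the level $j+1$ density thus changes by at most
\[
4pQK^2\Delta\,\sigma_{j+1}^{-2}\le1,
\]
by \eqref{sigma} and (C1). Since $W_n$ vanishes outside $U^n$, the integral changes by a factor of at most $e$. This gives \eqref{avg}.
\end{proof}

\subsection{From the average to every initial point}

\begin{lemma}\label{smooth}
If \eqref{avg} holds for all $a,\theta$ and $n\le Q$, then $(H)_{j+1}$ holds.
\end{lemma}

\begin{proof}
Fix $z$. Since $U$ has volume one, (A2) remains true with $m$ in place of $\ell$. So the image of Lebesgue measure on $U^m$ under $\uu\mapsto g_\uu(z)$ has a density $\varrho$ with respect to $\nu$. Put
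\[
\Theta=\exp(8pQ^{3/4}/s),\qquad S=\{\uu\in U^m: w(z,\uu)>\Theta\ \text{ or }\ \varrho(g_\uu(z))>\Theta\}.
\]
We have $\nu(\varrho>\Theta)\le\Theta^{-1}$. By (A2) and \eqref{tame},
\[
\Leb(S)\le K\Theta^{-s}+e^{m^{3/2}}\Theta^{-2}\le2e^{Q^{3/4}}\Theta^{-s}.
\]
By \eqref{sigma}, the first $m$ steps of the level $j+1$ chain have density at most $e^{2pQ^{3/4}}$. Cauchy--Schwarz and \eqref{tame} bound the expectation of $w\mathbf 1_S$ by
\[
e^{2pQ^{3/4}}\cdot\sqrt2\,e^{Q^{3/4}}\Theta^{-s/2}\le\tfrac12.
\]
Splitting the first block according to whether $\uu\in S$, we obtain
\[
Z_{j+1}(a,\theta,z,n)\le\tfrac12Z_{j+1}^*(n-m)+e^{2pQ^{3/4}}\Theta^2\int Z_{j+1}(a,\theta+m\omega,z',n-m)\,d\nu(z').
\]
For $n\le Q$, \eqref{avg} bounds the last term by $\exp(\zeta_jn+20pQ^{3/4}/s)$. Starting from $Z^*_{j+1}(0)=1$, induction on $n$ gives
\[
Z_{j+1}^*(n)\le2\exp\bigl(\zeta_jn+20pQ^{3/4}/s\bigr)\le\exp\bigl(\zeta_jn+Q^{7/8}\bigr)\qquad(n\le Q).
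\]
For general $n$, apply \eqref{submult} to $\lfloor n/Q\rfloor$ blocks of length $Q$ and one shorter block. This gives $Z^*_{j+1}(n)\le\exp(\zeta_jn+nQ^{-1/8}+Q^{7/8})$, which is $(H)_{j+1}$.
\end{proof}

\section{Positive exponents in dynamical space}

\subsection{Proof of Proposition \ref{prop}}
By \eqref{submult}, $(H)_{j_0}$ holds on $\mathcal A$. Let $\mathcal G(w)$ be the part of $\mathcal A\cap\mathcal B$ on which every $(H)_j$ holds. By Lemmas \ref{exclusion} and \ref{smooth}, the rest of $\mathcal A\cap\mathcal B$ has probability at most $\sum_{j\ge j_0}e^{-n_j}\le2e^{-m}$.

Fix $(a,\theta,z)$ and a multiple $n>m$ of $m$. Choose $j$ with $n_j<n\le n_{j+1}$. Since $(H)_j$ belongs to $\mathcal F_j$ and contains $\mathcal G(w)$, Lemma~\ref{compare} gives
\[
\E\bigl[\mathbf 1_{\mathcal G(w)}\widehat W_n\bigr]\le e^{3p}\exp\bigl(2m^{-1/4}n+n^{7/8}\bigr).
\]
Markov's inequality and the Borel--Cantelli lemma complete the proof. \qed

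\subsection{Proof of part (a) of the Main Theorem}
Take $j_0=0$ and
\[
w_0(z,\uu)=e^{t\gamma N}\,\mm\bigl(Df_\uu(x)|E\bigr)^{-t}.
\]
Integrating one variable at a time and using (A1) and (C2), we get $\int w_0^2\,d\uu\le K^{2N}\le e^{N^{3/2}}$. So $w_0$ is a weight. By (A3), $\mathcal B\subset\mathcal A$. Put $\mathcal G=\mathcal G(w_0)$; it has the probability required in the theorem.

On $\mathcal B$ the true forcing takes values in $U$. Since $\mm$ is supermultiplicative along orbits,
\[
\widehat W_n\ge e^{t\gamma n}\,\mm(Df^n|E)^{-t}\ge e^{t\gamma n}\,\sv_k(Df^n)^{-t}.
\]
Proposition~\ref{prop} gives $\liminf\frac1n\log\sv_k(Df^n)\ge\gamma'$ along multiples of $N$. One further step increases $\sv_k$ by a factor of at most $K$, so the same bound holds along all integers. For each $(a,\theta,z)$ this is true almost surely on $\mathcal G$. Fubini's theorem in $(\theta,z)$ proves (a). \qed

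\section{SRB measures}

An \emph{empirical measure} of a point $y$ is a weak limit point of $\frac1n\sum_{i<n}\delta_{F^i(y)}$. We use two published results about a map $F$ of a closed manifold.

\begin{itemize}
\item (Burguet \cite{Bu}.) If $F$ is $C^\infty$, then Lebesgue almost every $y$ has an empirical measure $\mu$ whose entropy satisfies
\[
h_\mu(F)\ge\max_l\ \limsup_{n\to\infty}\tfrac1n\log\|\wedge^lDF^n(y)\|.
\]
\item (Qian and Zhu \cite{QZ}, extending \cite{LY}.) Suppose $F$ is $C^2$, $\mu$ is invariant and $\log|\det DF|\in L^1(\mu)$. Then $\mu$ is SRB if and only if $h_\mu(F)$ equals the integral of the sum of the positive Lyapunov exponents.
\end{itemize}

To combine them we must show that typical orbits expand as fast as their empirical measures. For this we apply Proposition~\ref{prop} again, starting from arbitrarily high levels.

\subsection{Losses over long blocks}
For a block of length $m=n_j$ with derivative $A=Df_\uu(x)$, define the non-negative losses
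\[
\mathcal L_0=\log\frac{\|\wedge^kA\|}{|\det(A|E)|},\qquad \mathcal L_1=\bigl(\gamma'm-\log\mm(A|E)\bigr)^+.
\]

\begin{lemma}\label{loss}
There is $\tau>0$ such that, for all large $j$,
\[
w_j=\exp\bigl(\tau(\mathcal L_0+\mathcal L_1)-m^{7/8}\bigr)
\]
is a weight of length $m=n_j$, and on $\mathcal G$ it satisfies $Z_j^*(m)\le1$.
\end{lemma}

\begin{proof}
We have $\mathcal L_0+\mathcal L_1\le Cm+(k+1)\sum_i\log^+\|Df_{u_i}(x_i)^{-1}\|$. So \eqref{tame} follows from (A1) if $\tau$ is small and $j$ is large.

Write $A=A''A'$, where $A'$ corresponds to the first $\ell$ steps, and let $(x',E')$ be the state after these steps. Then
\[
\mathcal L_0\le\log\frac{\|\wedge^kA''\|}{|\det(A''|E')|}+k\log\bigl(\|A'\|\,\|A'^{-1}\|\bigr).
\]
Fix $u_\ell,\dots,u_{m-1}$, so that $A''$ depends only on $x'$. Let $E_0$ be the span of its top $k$ right singular vectors. The ratio above is at most the reciprocal of the modulus of the determinant of the orthogonal projection from $E'$ to $E_0$. For a uniformly distributed plane $E'$, this modulus is less than $\delta$ with probability at most $C\delta^{c}$, where $C$ and $c$ depend only on $d$.

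By (A2) for the first term and (A1) for the second, the integral of $e^{2\tau\mathcal L_0}$ over the first $\ell$ variables is at most a constant independent of $j$, provided $\tau$ is small. By \eqref{sigma}, the level $j$ chain therefore satisfies
\[
\E\,e^{2\tau\mathcal L_0}\le C\exp\bigl(2p\ell m^{1/4}\bigr).
\]
On $\mathcal G$, property $(H)_j$ for $w_0$ gives $\E\,e^{t\mathcal L_1}\le1+e^{m^{7/8}}$. Both expectations are restricted to $U^m$. Take $2\tau\le t$ and apply Cauchy--Schwarz.
\end{proof}

\subsection{Proof of part (b) of the Main Theorem}
Fix $a$ and write $F=F_a$. By Proposition~\ref{prop} and Borel--Cantelli, almost every $\phi\in\mathcal G$ lies in $\mathcal G(w_j)$ for all large $j$. For such $j$, put $m=n_j$ and $\delta_j=3m^{-1/8}/\tau$. By Fubini's theorem, almost surely, for almost every $(\theta,z)$, the losses $\mathcal L_0+\mathcal L_1$ of the first $q$ blocks add up to at most $(\delta_j+o(1))qm$ as $q\to\infty$.

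The quantity $\log|\det(A|E)|$ is additive along the orbit, and
\[
\log|\det(A|E)|\ge\log^+\|\wedge^kA\|-\mathcal L_0-k\mathcal L_1.
\]
Also $\mm(A|E)\le\sv_k(A)$. Write $y=(\theta,x)$, $A_i=Df^m(F^{im}y)$ and
\[
\chi(y)=\limsup_{n\to\infty}\tfrac1n\log\|\wedge^kDf^n(y)\|.
\]
For almost every $y$ we obtain
\begin{align}
\limsup_{q\to\infty}\frac1{qm}\sum_{i<q}\log^+\|\wedge^kA_i\|&\le\chi(y)+k\delta_j,\label{e1}\\
\limsup_{q\to\infty}\frac1{qm}\sum_{i<q}\bigl(\gamma'm-\log\sv_k(A_i)\bigr)^+&\le\delta_j.\label{e2}
\end{align}

By (A1) and Fubini's theorem, $Df$ is almost surely invertible at almost every $y$. So preimages of null sets under $F$ are null, and $\chi\circ F=\chi$ almost everywhere. We may therefore average \eqref{e1} and \eqref{e2} over the starting points $y,Fy,\dots,F^{m-1}y$. The summands in \eqref{e1} are continuous functions of the point, and those in \eqref{e2} are lower semicontinuous. Thus, for almost every $y$, every empirical measure $\mu$ of $y$ satisfies
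\begin{align}
\int\tfrac1m\log^+\|\wedge^kDf^m\|\,d\mu&\le\chi(y)+k\delta_j,\label{e3}\\
\int\bigl(\gamma'-\tfrac1m\log\sv_k(Df^m)\bigr)^+d\mu&\le\delta_j\label{e4}
\end{align}
for all large $j$.

Let $\chi_1\ge\dots\ge\chi_d$ be the fibre exponents of $\mu$; the other $r$ exponents of $F$ vanish. Let $j\to\infty$. Fatou's lemma and \eqref{e4} give $\chi_k\ge\gamma'$ at $\mu$-almost every point. Subadditivity and \eqref{e3} give
\[
\int(\chi_1+\dots+\chi_k)\,d\mu\le\chi(y).
\]
If $k<d$, the hypothesis on $\wedge^{k+1}Df_u$ forces $\chi_{k+1}<0$. So the positive exponents are exactly $\chi_1,\dots,\chi_k$. Moreover $\log|\det DF|\in L^1(\mu)$. For $k=d$ this follows from \eqref{e4}, and for $k<d$ from invertibility on a compact set.

Now choose such a $y\in\T^r\times D$ to which Burguet's theorem also applies, and let $\mu$ be the empirical measure it provides. Then
\[
h_\mu(F)\ge\chi(y)\ge\int(\chi_1+\dots+\chi_k)\,d\mu.
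\]
By Ruelle's inequality, equality holds for $\mu$ and for almost every ergodic component of $\mu$. By the theorem of Qian and Zhu, almost every component is an SRB measure. This proves (b).

If $k=d$, unstable manifolds are open subsets of fibres, because the rotation is an isometry. An SRB measure then has absolutely continuous conditional measures on the fibres. Its projection to $\T^r$ is Lebesgue measure, by unique ergodicity. Hence it is absolutely continuous, as stated in the introduction. \qed

\end{document}
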